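\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\P}{\mathcal{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
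\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

\begin{document}

\title{Multiple cover formula for abelian varieties of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper extends the multiple cover formula from abelian surfaces to polarized abelian varieties of any dimension. Stable maps are replaced by homomorphisms to the fibers of an arbitrary degenerating family of principally polarized abelian varieties, of which Jacobians are one example. We express the reduced cohomology classes of every polarization type, with every insertion, through those of type $(1,\dots,1,D)$. The coefficients are given by two-row Kostka--Foulkes polynomials.

For the universal family, this gives linear relations between non-zero Noether--Lefschetz classes in every dimension. For Jacobians, it gives the formulas for curves in abelian surfaces and threefolds. The proof compares two lifts of one ordinary abelian variety to characteristic zero.
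\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preliminaries and problem setting}

\subsubsection{Polarized abelian varieties} Let $A$ be a complex abelian variety of dimension $h$, with dual $\hA$. A polarization $\lambda:A\to\hA$ has a \emph{type} $d=(d_1,\dots,d_h)$, where $d_1|\cdots|d_h$ and $\ker\lambda\simeq(\bigoplus\ZZ/d_i)^2$. We identify the type with the group $\bigoplus\ZZ/d_i$ and write $D=d_1\cdots d_h$. The types $(1,\dots,1,D)$ are called \emph{cyclic}. The polarization is also a skew form on $H_1(A,\ZZ)=H^1(\hA,\ZZ)$, hence a curve class $\beta\in H_2(\hA,\ZZ)$. For surfaces, cyclic types correspond to primitive classes.

\subsubsection{Curves in abelian surfaces} For $h=2$, let $N_{g,d}$ count the genus $g$ curves of class $\beta$ through $g$ general points. The primitive case was computed by J.~Bryan and N.~C.~Leung \cite{BL}. By tropical enumeration, T.~Blomme \cite{Bl1} proved that
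\begin{equation}\label{eq-points}
N_{g,(d_1,d_2)}=\sum_{k|d_1}k^{4g-3}N_{g,(1,d_1d_2/k^2)},
\end{equation}
with variants for fixed linear systems and for refined tropical counts. He gave a shorter proof in \cite{Bl2}.

Formula \eqref{eq-points} is the point case of a conjecture of G.~Oberdieck \cite{Ob1} on all reduced Gromov--Witten invariants of abelian surfaces. This conjecture is now a theorem of T.~Blomme and F.~Carocci \cite{BC}, valid for classes in $H^*(\Mbar_{g,n},\QQ)$. G.~Oberdieck and R.~Pandharipande \cite{OP} derive it from a conjectural GW/PT correspondence, and prove it unconditionally for points and a $\lambda$-class.

\subsubsection{Higher dimension} For threefolds, J.~Bryan, G.~Oberdieck, R.~Pandharipande and Q.~Yin conjectured a formula with more intricate coefficients \cite[\S 7.6]{BOPY}. For $h\geqslant4$, the reduced Gromov--Witten classes of non-degenerate curve classes vanish for dimension reasons, and to our knowledge no formula has been proposed. In a related setting, Oberdieck \cite{Ob2} attributes such vanishing to the Torelli locus being too small, and asks for compactified cycles of homomorphisms between abelian varieties. This is the point of view we adopt.

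\subsubsection{From curves to homomorphisms} Up to translation, a map from a curve $C$ to $\hA$ is a homomorphism $A\to\Pic^0(C)$. It has class $\beta$ when the theta polarization pulls back to $\lambda$.

This description does not require the target to be a Jacobian. Let $S$ be smooth and proper, and let $G\to S$ be a semi-abelian scheme of relative dimension $g\geqslant h$. Assume that $G$ is generically abelian, with a principal polarization $\theta$ and $n$ sections. We call this a \emph{family}. The homomorphisms $\phi:A\to G_s$ with $\phi^*\theta=\lambda$ form a proper space with a reduced class of codimension $gh-\binom h2$, and the sections give evaluation maps to $\hA$. For each insertion $\gamma\in H^*(\hA^n,\QQ)$ we get a class
$$Z_S(d)(\gamma)\in H^*(S,\QQ).$$
Insertions on different abelian varieties are compared by any isomorphism of $H^1(-,\QQ)$ preserving the polarization forms, and the class then only depends on the type. Definitions are in Section \ref{sec-families}. For the family of Jacobians, these are the reduced Gromov--Witten classes.

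\subsection{Results}

\subsubsection{Multiple cover formula} For a prime $p$, consider the $\FF_{p^2}[[x]]$-module
$$\bigoplus_i\FF_{p^2}[[x]]/(x^{v_p(d_i)}),$$
and let $n_p(j)$ be its number of submodules of length $j$. For $k^2|D$, set
$$\kappa_d(k)=\prod_p\big(n_p(v_p(k))-n_p(v_p(k)-1)\big).$$
This is a non-negative integer. Each factor is a Kostka--Foulkes polynomial evaluated at $p^2$.

\begin{theom}[\ref{theo-main}]
Let $g\geqslant h\geqslant1$. For every family, every type and every insertion,
$$Z_S(d_1,\dots,d_h)=\sum_{k^2|D}\kappa_d(k)\,k^{2g-2h+1}\,Z_S(1,\dots,1,D/k^2).$$
\end{theom}

\subsubsection{Noether--Lefschetz cycles} Take for $S$ a toroidal compactification of the moduli space of principally polarized abelian varieties, and $n=0$. Then $Z_S(d)$ is the class of the closure of the locus of pairs $(B,\phi:A\to B)$. It is non-zero for all $g\geqslant h$, so the formula has content in every dimension. It reduces all these classes to loci defined by elliptic curves (Corollary \ref{coro-NL}). Loci of this kind, with a varying elliptic curve, are the subject of \cite{GL,COP,GGI}. To our knowledge, the statement on this compactification is new for every $h\geqslant2$.

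\subsubsection{Relation to Gromov--Witten invariants} Restricting to Jacobians gives back the formulas for curves (Corollary \ref{coro-GW}). For $h=2$ we have $\kappa_d(k)=k^2$ if $k|d_1$ and $0$ otherwise, and we recover \eqref{eq-points} and the theorem of \cite{BC} for non-degenerate classes. For $h=3$, the numbers $\kappa_d(k)/k^2$ are the coefficients predicted in \cite{BOPY}. Both are thus low-dimensional cases of one formula.

\subsubsection{Ordinary reduction} The key idea of \cite{Bl2}, also used in \cite{BC}, is that a single degenerate surface can be smoothed to polarized surfaces of different types, by twisting the gluing with a torsion element. We use a $p$-adic version of this idea. The degenerate surface becomes an ordinary abelian variety in characteristic $p$, and the twist becomes a root of unity in its Serre--Tate coordinates. The specialization of the space of homomorphisms is then an explicit cycle (Proposition \ref{prop-special}). No degeneration formula or tropical correspondence is needed.

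\subsubsection{Range of the result} The theorem is cohomological, and $A$ is fixed. The classes cannot be replaced by Chow classes in this generality, see Remark \ref{rem-chow}. We prove nothing about classes in which $A$ varies, as in \cite{Ob2}.

\subsection{Structure of the paper}

Section \ref{sec-tool} contains two combinatorial identities and recalls Serre--Tate coordinates. Section \ref{sec-families} defines the reduced classes and reduces their study to a universal family. Section \ref{sec-ordinary} computes the specialization and proves the formula. Section \ref{sec-conseq} gives the consequences and some examples. All Chow groups have rational coefficients.

\section{Arithmetic toolbox}\label{sec-tool}

\subsection{Counting submodules}

Let $q$ be a prime power and $\mu$ a partition of size $|\mu|$. The order of the parts is irrelevant, and zero parts are ignored. Put $M_\mu=\bigoplus\FF_q[[x]]/(x^{\mu_i})$, and define
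$$F_\mu(t)=\sum_{U\subset M_\mu}t^{\dim U},\qquad(1-t)F_\mu(t)=\sum_jK_j(\mu;q)\,t^j,$$
where $U$ runs over submodules. By duality, $F_\mu(t)=t^{|\mu|}F_\mu(1/t)$.

\begin{lem}\label{lem-F}
\begin{enumerate}[label=(\roman*)]
\item If $w\geqslant0$ and all parts of $\mu$ are at most $w+1$, then
$$(1-t)F_{(w,\mu)}(t)=F_\mu(qt)-t^{w+1}q^{|\mu|}F_\mu(t/q).$$
\item If $1\leqslant b\leqslant a$ and $\nu$ has $r$ parts, all at least $a$, then
$$F_{(\nu,a,b)}(t)-F_{(\nu,a+1,b-1)}(t)=q^{b(r+1)}t^bF_{(\nu,a-b)}(t).$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) The submodules of $M_{(w+1)}\oplus M_\mu$ that do not surject onto the first factor are those of $M_{(w)}\oplus M_\mu$. A submodule that does surject is given by its intersection $U$ with $M_\mu$ and an arbitrary element of $M_\mu/U$. Hence
$$F_{(w+1,\mu)}(t)=F_{(w,\mu)}(t)+t^{w+1}q^{|\mu|}F_\mu(t/q).$$
Duality turns this into $F_{(w+1,\mu)}(t)=tF_{(w,\mu)}(t)+F_\mu(qt)$. Subtracting gives (i).

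(ii) For $a\geqslant b\geqslant0$, part (i) gives
\begin{equation}\label{eq-two}
F_{(a,b)}(t)=\sum_{j=0}^bq^jt^j(1+t+\cdots+t^{a+b-2j}),
\end{equation}
which proves the case $r=0$. We now add the parts of $\nu$ in increasing order. Assume the identity for $\nu$, put $\rho=(\nu,a-b)$, and let $w$ be at least $a$ and at least every part of $\nu$. Part (i) applies to all three partitions. The left side for $(w,\nu)$, multiplied by $1-t$, therefore equals
$$q^{b(r+1)}\Big((qt)^bF_\rho(qt)-t^{w+1}q^{|\rho|+2b}(t/q)^bF_\rho(t/q)\Big)=q^{b(r+2)}t^b(1-t)F_{(w,\rho)}(t).\qedhere$$
\end{proof}

Any partition with at least two parts can be written $(\nu,a,b)$ as in (ii). The partition $(\nu,a+1,b-1)$ has the same size, no more parts, and a larger sum of squares. So (ii) reduces every partition to one-part partitions in finitely many steps. In particular, for $2j\leqslant|\mu|$, the number $K_j(\mu;q)$ is a polynomial in $q$ with non-negative integer coefficients.

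\begin{rem}
These polynomials are classical: they are the cocharge Kostka--Foulkes polynomials of shape $(|\mu|-j,j)$ and weight $\mu$, see \cite{But}. Identity (ii) is known from the exact sequences for fusion products of $\mathfrak{sl}_2$-modules \cite{CV}.
\end{rem}

Let $\mu(p)$ be the partition formed by the $v_p(d_i)$. The coefficient from the introduction is
$$\kappa_d(k)=\prod_pK_{v_p(k)}(\mu(p);p^2).$$

\begin{expl}\label{ex-low}
For $h=2$, formula \eqref{eq-two} gives $\kappa_d(k)=k^2$ if $k|d_1$, and $0$ otherwise.

For $h=3$, let $\mu=(w,a,b)$ with $w\geqslant a\geqslant b$, and let $2j\leqslant|\mu|$. The coefficient of $t^j$ in $F_{(a,b)}$ is the sum of the $q^i$ with $0\leqslant i\leqslant\min(j,b,a+b-j)$. In Lemma \ref{lem-F}(i), the second term contributes to $t^j$ only if $j>w$. It then removes the $q^{j+i}$ with $|\mu|-2j<i\leqslant a+b-j$. Hence
$$K_j(\mu;q)=q^j\sum_{0\leqslant i\leqslant\min(j,\,b,\,a+b-j,\,|\mu|-2j)}q^i.$$
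So $\kappa_d(k)=0$ unless $k|d_1d_2$, and then $\kappa_d(k)=k^2\sum\delta^2$, summed over the divisors $\delta$ of $\gcd(k,d_1,d_1d_2/k,D/k^2)$.
\end{expl}

\subsection{Twisted sums over subgroups}\label{sec-twisted}

Fix a prime $p$, an integer $s$, and a function $z$ from isomorphism classes of finite abelian $p$-groups to a $\QQ$-vector space. For such a group $\Gamma$ and $T\in\wedge^2\Gamma$, set
$$\Phi(\Gamma,T)=\sum_{\Gamma_1}[\Gamma:\Gamma_1]^s\,|{\wedge^2}(\Gamma/\Gamma_1)|\,z(\Gamma_1).$$
The sum is over the subgroups $\Gamma_1$ such that $T$ vanishes in $\wedge^2(\Gamma/\Gamma_1)$.

\begin{lem}\label{lem-twist}
Let $\Gamma=\langle f_1\rangle\oplus\cdots\oplus\langle f_{r+2}\rangle$, where $f_1$ has order $p^b$, $f_2$ has order $p^a$ with $1\leqslant b\leqslant a$, and the other $f_i$ have order at least $p^a$. Let $\Gamma^-$ be obtained by replacing the first two summands by $\ZZ/p^{a-b}$. If $T$ is a unit multiple of $p^{b-1}f_1\wedge f_2$, then
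$$\Phi(\Gamma,0)-\Phi(\Gamma,T)=p^{b(2s+2r+1)}\,\Phi(\Gamma^-,0).$$
\end{lem}

\begin{proof}
Extend scalars to $\CC$. The characters of $\wedge^2\Gamma$ are the alternating forms $\omega:\Gamma\times\Gamma\to\CC^*$. Those of $\wedge^2(\Gamma/\Gamma_1)$ are the forms whose radical contains $\Gamma_1$. Orthogonality of characters gives, for any $\Gamma$ and $T$,
\begin{equation}\label{eq-fourier}
\Phi(\Gamma,T)=\sum_\omega\omega(T)\,W(\omega),\qquad W(\omega)=\sum_{\Gamma_1\subset\rad\omega}[\Gamma:\Gamma_1]^sz(\Gamma_1).
\end{equation}
The weight $W(\omega)$ is unchanged when $\omega$ is raised to a power prime to $p$. Our $T$ has order $p$, so averaging over these powers gives
$$\Phi(\Gamma,0)-\Phi(\Gamma,T)=\frac p{p-1}\sum_{\omega(T)\neq1}W(\omega).$$

Let $\Gamma_2=\bigoplus_{i\geqslant2}\langle f_i\rangle$. A form $\omega$ is a pair consisting of a character $\psi=\omega(f_1,-)$ of $\Gamma_2$ with $\psi^{p^b}=1$ and a form $\omega_2$ on $\Gamma_2$. We have $\omega(T)\neq1$ exactly when $\psi(f_2)$ has order $p^b$. There are $(p^b-p^{b-1})p^{br}$ such characters. Fix one of them.

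For $i\geqslant3$, subtract a multiple of $f_2$ from $f_i$ so that $\psi(f_i)=1$. This gives another basis of $\Gamma_2$ with the same orders, because $f_i$ has order at least $p^a$. Thus
$$\ker\psi=\langle p^bf_2\rangle\oplus\bigoplus_{i\geqslant3}\langle f_i\rangle\simeq\Gamma^-.$$
Restricting $\omega_2$ to a form $\omega^-$ on $\ker\psi$ raises each of the $r$ values $\omega_2(f_2,f_i)$, an arbitrary $p^a$-th root of unity, to the power $p^b$. So every $\omega^-$ comes from exactly $p^{br}$ forms $\omega_2$.

An element $uf_1+x$ with $x\in\Gamma_2$ lies in $\rad\omega$ if and only if $\psi(x)=1$ and $\omega_2(x,-)=\psi^{-u}$. Given $x\in\ker\psi$, such a $u$ exists exactly when $x\in\rad\omega^-$, and it is unique modulo $p^b$. Hence $\rad\omega\simeq\rad\omega^-$. Since $|\Gamma|=p^{2b}|\Gamma^-|$, we get $W(\omega)=p^{2bs}W(\omega^-)$. Summing and using \eqref{eq-fourier} for $\Gamma^-$, we obtain $\Phi(\Gamma^-,0)$ multiplied by
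$$\frac p{p-1}(p^b-p^{b-1})\,p^{2br}p^{2bs}=p^{b(2s+2r+1)}.\qedhere$$
\end{proof}

\subsection{About Serre--Tate coordinates}\label{sec-ST}

Let $\FF=\overline{\FF}_p$, let $R$ be its ring of Witt vectors with a primitive $p$-th root of unity $\zeta$ adjoined, and let $K$ be the fraction field of $R$. Fix an isomorphism $\overline K\simeq\CC$. For an ordinary abelian variety $A_0$ over $\FF$, the Tate module $T_pA_0$ of $\FF$-points is free of rank $\dim A_0$ over $\ZZ_p$.

\begin{theo}[{\cite[Theorem 2.1]{Ka}}]\label{theo-ST}
Over an Artinian local $R$-algebra with maximal ideal $\mathfrak m$ and residue field $\FF$, the deformations of $A_0$ correspond functorially to the bilinear forms $\eta:T_pA_0\times T_p\hA_0\to1+\mathfrak m$. The dual deformation has the transposed form. A homomorphism $\phi:A_0\to B_0$ of ordinary abelian varieties lifts to given deformations if and only if $\eta_B(\phi x,y)=\eta_A(x,\widehat\phi y)$ for all $x,y$.
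\end{theo}

Let $\lambda_0$ be a polarization of $A_0$, of any degree. We use it to view $M=T_pA_0$ as a sublattice of $M'=T_p\hA_0$. Then $\Delta=M'/M$ is the $p$-primary part of $(\ker\lambda_0)(\FF)$. Its Pontryagin dual is $\widehat\Delta=M^*/M'^*$, where stars denote $\ZZ_p$-duals.

A bilinear form $\xi:M\times M'\to p^{-1}\ZZ_p$ defines a formal lift of $A_0$ over $R$, with $\eta=\zeta^{p\xi}$. Extend $\xi$ to $M\otimes\QQ_p$ and put
$$\tau(x,y)=\xi(x,y)-\xi(y,x).$$
By Theorem \ref{theo-ST}, the polarization $\lambda_0$ lifts exactly when $\tau$ is integral on $M$. In that case the lift is algebraic, and we get a polarized abelian scheme $\A_\xi$ over $R$. Its \emph{twist} is the image $T\in\wedge^2\widehat\Delta$ of $\tau\in\wedge^2M^*$. Its \emph{type} is the type of its geometric generic fiber.

The prime-to-$p$ part of the type does not depend on $\xi$. For $\xi=0$ we get the canonical lift, whose $p$-divisible group splits into \'etale and multiplicative parts. The kernel of the polarization on it is the product of $\Delta$ and its Cartier dual. So the $p$-part of the type of the canonical lift is $\Delta$.

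\section{Families, homomorphisms and reduced classes}\label{sec-families}

Throughout, $g\geqslant h\geqslant1$ and $n\geqslant0$ are fixed, and
$$m=g-h,\qquad e=\binom{m+1}2,\qquad c=\binom{g+1}2-e=gh-\binom h2.$$

\subsection{Families and homomorphisms}

\begin{defi}
A \emph{family} is a smooth proper connected Deligne--Mumford stack $S$ over $\CC$ with a semi-abelian scheme $G\to S$ of relative dimension $g$. Over a dense open substack $S^\circ$, we require $G$ to be abelian and endowed with a principal polarization $\theta$ and sections $s_1,\dots,s_n$.
\end{defi}

Examples are the Jacobians over $\Mbar_{g,n+1}$, the Prym varieties of unramified double covers over the space of admissible covers, and the universal families below.

Let $\B$ be the Poincar\'e bundle on $G\times_SG$ over $S^\circ$, defined using $\theta$, and let $\P_i$ be its restriction to $G\times s_i$. These bundles extend uniquely over $S$, together with their trivializations along the zero section. Indeed, extensions exist by regularity. Two of them differ by a divisor pulled back from $S$, because the fibers are smooth and connected, and the trivialization removes this ambiguity. By uniqueness, $\B$ is a biextension, the $\P_i$ are multiplicative, and both are compatible with pull-back of families. The same holds over any regular base.

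Let $(A,\lambda)$ be a polarized abelian variety of dimension $h$, and let $\phi:A_{S'}\to G_{S'}$ be a homomorphism over an $S$-scheme $S'$. The bundle $(\phi\times\phi)^*\B$ defines a homomorphism $\phi^*\theta:A_{S'}\to\hA_{S'}$, and $\phi^*\P_i$ defines a point $\ev_i(\phi)\in\hA(S')$. Over $S^\circ$, these are $\widehat\phi\theta\phi$ and $\widehat\phi\theta(s_i)$. Let $H_S(A)$ be the stack of homomorphisms with $\phi^*\theta=\lambda$. It comes with maps
$$\rho:H_S(A)\to S,\qquad\ev:H_S(A)\to\hA^n.$$
The same definition applies when $A$ is replaced by a polarized abelian scheme.

\subsection{The universal family}

Fix $N\geqslant3$. We use the following results of G.~Faltings and C.-L.~Chai \cite{FC}.
\begin{enumerate}[label=(U\arabic*)]
\item Over a normal noetherian base, a homomorphism of semi-abelian schemes defined on a dense open subset extends uniquely \cite[I.2.7]{FC}.
\item The moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure has smooth projective toroidal compactifications $X$ over $\ZZ[1/N,\zeta_N]$. They carry a semi-abelian scheme $G$ extending the universal one. Over $\CC$, the Kodaira--Spencer map identifies $T_X(-\log)$ with $\Sym^2\Lie G$ \cite[IV.5.7, IV.6.7, V.5.8]{FC}.
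\item Work over $\CC$, or over $R$ with $p\nmid N$. Let $x$ be a closed point of $X$ where $G$ has toric rank $r\geqslant1$. Then $\widehat\O_{X,x}=\widehat\O[[t_1,\dots,t_{r(r+1)/2}]]$. Here $\widehat\O$ is the deformation ring of a triple $(B',\theta',\epsilon)$, with $(B',\theta')$ principally polarized of dimension $g-r$ and $\epsilon\in(\widehat{B'})^r$. The boundary is defined by a product of some of the $t_i$. Over every Artinian quotient, $G$ is the extension of $B'$ by $\mathbb G_m^r$ with class $\epsilon$, and $\B$ is pulled back from the Poincar\'e bundle of $(B',\theta')$. This is the description of the boundary charts by degeneration data \cite[II--IV]{FC}.
\item The $n$-th fiber power of the universal abelian scheme has a smooth proper compactification $Y$ over $\ZZ[1/N,\zeta_N]$, with a morphism $f:Y\to X$ to a compactification as in (U2) \cite[VI.1.1]{FC}. It can be taken projective, see \cite{Lan}.
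\end{enumerate}
With the pull-back of $G$ and the $n$ tautological sections, $Y_\CC$ is a family.

\begin{prop}\label{prop-H}
Let $U$ be a smooth complex variety, or $\operatorname{Spec}R$ with $p\nmid N$. Let $(\A,\lambda)$ be a polarized abelian scheme of relative dimension $h$ over $U$.
\begin{enumerate}[label=(\roman*)]
\item The map $H_X(\A)\to X\times U$ is finite and unramified.
\item In each closed fiber of $H_X(\A)\to U$, the preimage of the boundary is nowhere dense.
\item In the complex case, $H_X(\A)\to U$ is smooth of relative dimension $e$. If $U$ is a point, the normal bundle of $H_X(\A)\to X$ has total Chern class $c(\Lie G)^h$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Since $\A$ is flat and proper and $G$ is separated, homomorphisms $\A\to G$ form a separated algebraic space, locally of finite presentation. It is unramified by the rigidity lemma. The condition $\phi^*\theta=\lambda$ is open and closed.

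Over a stratum of constant toric rank, $\phi$ is determined by the induced map $\overline\phi$ to the abelian part $B'$, and $\overline\phi^{\,*}\theta'=\lambda$. This fixes the Hilbert polynomial of the graph of $\overline\phi$. So $H_X(\A)$ is quasi-compact over each of finitely many strata, and thus of finite type. It satisfies the valuative criterion by (U1). Being proper and unramified, it is finite.

(ii) There is no non-trivial homomorphism from $\A$ to a torus. So a homomorphism to the extension in (U3) is the same as a homomorphism $\overline\phi:\A\to B'$ whose dual kills $\epsilon$. These conditions do not involve the $t_i$. The completed local ring of $H_X(\A)$ at a boundary point is therefore a power series ring in the $t_i$ over the deformation ring of such data $(B',\theta',\overline\phi,\epsilon)$. In particular, the equation of the boundary is a non-zero-divisor on the fiber.

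(iii) At an interior point $(B,\theta,\phi)$, a deformation of $(B,\theta)$ is a Lagrangian deformation of the Hodge filtration of $H_1(B,\CC)$. The map $\phi$ extends exactly when this Lagrangian contains the image of the Hodge filtration of $\A$, an isotropic direct summand of rank $h$. Such Lagrangians form the Lagrangian Grassmannian of a symplectic space of dimension $2m$. Hence the map is smooth of relative dimension $e$. Its relative tangent space is $\Sym^2L$, where $L$ is the kernel of the differential of $\widehat\phi\theta$.

At a boundary point, apply this to $B'$. The dual of $\overline\phi$ is surjective, so it is smooth of relative dimension $m-r$. By the description in (ii), the map is again smooth, of relative dimension
$$\binom{m-r+1}2+r(m-r)+\binom{r+1}2=e.$$

Now let $U$ be a point and write $H=H_X(\A)$. By (U1), $\widehat\phi\theta$ extends over $H$. Its composite with $\phi$ is the isogeny $\lambda$, so $\Lie G\simeq\O^h\oplus L$ on all of $H$. The $t_i$ are part of a system of coordinates on $H$, so the normal bundle is $T_X(-\log)/T_H(-\log)$. The subbundles $T_H(-\log)$ and $\Sym^2L$ of $\Sym^2\Lie G$ agree on the interior, hence everywhere. The normal bundle is thus the sum of $L^{\oplus h}$ and a trivial bundle.
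\end{proof}

\subsection{Reduced classes}

Let $S$ be a family. By Chow's lemma and resolution of singularities, there is a smooth projective variety $S'$ with a generically finite surjection $v:S'\to S$ and a morphism $u:S'\to Y_\CC$ such that the two pulled-back families agree generically. By (U1) they agree everywhere. Thus $H_{S'}(A)=S'\times_XH_X(A)$ is finite over $S'$. It follows that the unramified map $\rho:H_S(A)\to S$ is finite.

An unramified map is \'etale locally a closed immersion. It has a normal cone and a Segre class $s(H_S(A),S)$, with the usual properties \cite{Ful,Vis}.

\begin{defi}\label{def-red}
The \emph{reduced class} is
$$[H_S(A)]^\red=\big\{c(\Lie G)^h\cap s(H_S(A),S)\big\}_{\dim S-c}.$$
For $\gamma\in H^*(\hA^n,\QQ)$, we set $Z_S(A)(\gamma)=\rho_*\big(\ev^*\gamma\cap[H_S(A)]^\red\big)\in H^*(S,\QQ)$.
\end{defi}

Fix a symplectic $\QQ$-vector space $V$ of dimension $2h$. A \emph{frame} of $(A,\lambda)$ is a symplectic isomorphism from $V$ to $H^1(\hA,\QQ)=H_1(A,\QQ)$, with the form given by $\lambda$. A frame turns $Z_S(A)$ into a linear map $\wedge^*(V^{\oplus n})\to H^*(S,\QQ)$.

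\begin{prop}\label{prop-universal}
\begin{enumerate}[label=(\roman*)]
\item We have $[H_Y(A)]^\red=f^![H_X(A)]$ and $Z_S(A)=\frac1{\deg v}\,v_*u^*Z_Y(A)$.
\item The linear map $Z_S(A)$ is $\Sp(V)$-invariant. It only depends on the type $d$ of $(A,\lambda)$, and we denote it by $Z_S(d)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Proposition \ref{prop-H}, the map $j:H_X(A)\to X$ is a regular local immersion of codimension $c$, and its normal bundle has total Chern class $c(\Lie G)^h$. By \cite[Proposition 6.1(a)]{Ful}, the reduced classes over $Y$ and $S'$ are $j^![Y]$ and $j^![S']$. Gysin maps commute, so these equal $f^![H_X(A)]$ and $u^!f^![H_X(A)]$. Hence $Z_{S'}(A)=u^*Z_Y(A)$. By \cite[Proposition 4.2(a)]{Ful}, the Segre class over $S'$ pushes forward to $\deg v$ times the one over $S$. So $v_*Z_{S'}(A)=(\deg v)Z_S(A)$.

(ii) By (i), we may take $S=Y$. Let $\A\to U$ be the universal abelian scheme over a connected fine moduli space of abelian varieties of type $d$ with level structure. The space $H_X(\A)$ is smooth and proper over $U$. So the class $(\rho,\ev)_*f^![H_X(\A)]$ restricts on each fiber to the class defining $Z_Y$, which is therefore invariant under parallel transport. The monodromy group is arithmetic, hence Zariski dense in $\Sp(V)$. This gives the invariance, and thus independence of the frame and of $A$.
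\end{proof}

By (i), a linear relation between the $Z_Y(d)$, proved for a single level $N$, holds for every family.

\section{Ordinary reduction and the multiple cover formula}\label{sec-ordinary}

Fix a prime $p$ and a level $N$ prime to $p$. We consider $X$ and $Y$ over $R$, and use the notation of Section \ref{sec-ST}.

\subsection{From homomorphisms to subgroups}

Let $(A_0,\lambda_0)$ be an ordinary polarized abelian variety of dimension $h$ over $\FF$. For $x\in\Delta$, the condition $\phi(x)=0$ is closed in $H_X(A_0)$. So the group $\Delta\cap\ker\phi$ is constant on a dense open subset of each irreducible component. For a subgroup $Q\subset\Delta$, let $[H^Q(A_0)]$ be the sum, with multiplicity one, of the $e$-dimensional components on which this generic value is $Q$.

Recall that the specialization of a subvariety of the generic fiber is the cycle of the special fiber of its closure.

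\begin{prop}\label{prop-special}
Let $\A_\xi$ be a lift of $(A_0,\lambda_0)$ with twist $T$. The specialization of $[H_X(\A_\xi)_K]$ is the cycle
$$\sum_Q|Q|^{m+1}\,|{\wedge^2}Q|\;[H^Q(A_0)],$$
where $Q$ runs over the subgroups of $\Delta$ such that $T$ vanishes in $\wedge^2\widehat Q$.
\end{prop}

\begin{proof}[Idea of proof]
The general point of each component is ordinary. There, Serre--Tate coordinates describe $H_X(\A_\xi)$ by binomial equations in a formal torus. These equations are either inconsistent in characteristic zero, or define a flat scheme whose multiplicity is a lattice index. This parallels the realizability condition and the multiplicity of a tropical curve in \cite{Bl1,Bl2}.
\end{proof}

\begin{proof}
\textbf{Step A: reduction to ordinary points.} We show that $\dim H_X(A_0)\leqslant e$, and that the locus where the target is not an ordinary abelian variety has dimension less than $e$.

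Let $(B,\theta,\phi)$ be a geometric point of the interior. Let $A'$ be the reduced identity component of $\ker(\widehat\phi\theta)$, an abelian variety of dimension $m$, and let $\theta'$ be the restriction of $\theta$ to it. The map $A_0\times A'\to B$ is an isogeny, and $\theta$ pulls back to $\lambda_0\times\theta'$. Its kernel is the graph of a homomorphism $J\to A'$, for a subgroup scheme $J\subset\ker\lambda_0$. In particular, $\deg\theta'$ is bounded in terms of $\deg\lambda_0$.

As $A_0$ is ordinary, $\ker\lambda_0$ is the product of an \'etale group and a group of multiplicative type. So there are finitely many choices for $J$ and for $J\to A'$, and no new ones appear under an extension of algebraically closed fields. Hence $(B,\theta,\phi)$ is defined over any algebraically closed extension of $\FF$ over which $(A',\theta')$ is defined. Moreover, $B$ is ordinary if and only if $A'$ is.

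By P.~Norman and F.~Oort \cite{NO}, the moduli space over $\FF$ of abelian varieties of dimension $m$ with a polarization of any fixed degree has dimension $e$, and its non-ordinary locus has smaller dimension. Comparing transcendence degrees proves the claim on the interior. By Proposition \ref{prop-H}(ii), the boundary has dimension less than $e$.

The specialization is an $e$-dimensional cycle on $H_X(A_0)$. It thus suffices to compute its multiplicity at an ordinary closed point $(B,\theta,\phi)$.

\smallskip
\textbf{Step B: local equations.} Let $P=T_pB$. The map $\phi$ embeds $M$ in $P$, and $\alpha=T_p(\widehat\phi\theta):P\to M'$ restricts on $M$ to the inclusion $M\subset M'$. Let $I$ be the saturation of $M$ in $P$. Then $\alpha$ identifies $I$ with a lattice between $M$ and $M'$, and $Q=I/M$ is $\Delta\cap\ker\phi$.

By Theorem \ref{theo-ST}, deformations of $(B,\theta)$ are symmetric forms on $P$. So the completed local ring of $X$ is the completed group algebra $R[[S^2P]]$, where $S^2P$ is the symmetric quotient of $P\otimes P$. By the same theorem, the completed local ring of $H_X(\A_\xi)$ is its quotient by the relations
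\begin{equation}\label{eq-local}
[xy]=\chi(x\otimes y),\qquad\text{where }\chi(x\otimes y)=\zeta^{p\,\xi(x,\alpha y)},\quad x\in M,\ y\in P.
\end{equation}
The condition $\phi^*\theta=\lambda$ adds no equation, by rigidity.

Choose a basis $y_1,\dots,y_g$ of $P$ and powers $n_1|\cdots|n_h$ of $p$ such that the $x_i=n_iy_i$, for $i\leqslant h$, form a basis of $M$. Then $Q\simeq\bigoplus\ZZ/n_i$.

\smallskip
\textbf{Step C: consistency of the equations.} The kernel of $M\otimes P\to S^2P$ is generated by the elements
$$\frac{n_j}{n_i}\,x_i\otimes y_j-x_j\otimes y_i,\qquad i<j\leqslant h.$$
The character $\chi$ is trivial on such an element exactly when
$$n_j\big(\xi(y_i,y_j)-\xi(y_j,y_i)\big)=\frac{\tau(x_i,x_j)}{n_i}$$
lies in $\ZZ_p$. On the other hand, $\widehat Q=M^*/I^*$, so
$$\wedge^2\widehat Q=\bigoplus_{i<j\leqslant h}(\ZZ/n_i)\,x_i^*\wedge x_j^*,$$
and the image of $T$ has coordinates $\tau(x_i,x_j)$. Thus $\chi$ is trivial on the kernel if and only if $T$ vanishes in $\wedge^2\widehat Q$.

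If this fails, the relations \eqref{eq-local} force $\zeta=1$ in the local ring. The closure of the generic fiber then misses the point, and the multiplicity is zero.

\smallskip
\textbf{Step D: multiplicities.} Assume that $\chi$ is trivial on the kernel. The image of $M\otimes P$ has the basis $n_iy_iy_j$, with $i\leqslant h$ and $i\leqslant j\leqslant g$. In the coordinates $u_{ij}=[y_iy_j]-1$, the relations become
$$(1+u_{ij})^{n_i}=\chi(x_i\otimes y_j),\qquad i\leqslant h,\quad i\leqslant j\leqslant g.$$
The quotient ring is finite and free over the ring of power series in the remaining $e$ coordinates, so it is flat over $R$. Its special fiber is given by $u_{ij}^{n_i}=0$. It has a single component, which is smooth when reduced and has multiplicity
$$\prod_{i\leqslant h}n_i^{\,g-i+1}=|Q|^{m+1}\prod_{i\leqslant h}n_i^{\,h-i}=|Q|^{m+1}\,|{\wedge^2}Q|.\qedhere$$
\end{proof}

\begin{expl}
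Let $g=h=2$ and let $\lambda_0$ be $p$ times a principal polarization. Each $Q\subset(\ZZ/p)^2$ gives one isogeny. For $T=0$, the multiplicities add up to $1+(p+1)p+p^3$, the number of Lagrangian subgroups for the type $(p,p)$. For $T\neq0$ the last term disappears. We are left with $1+p+p^2$, the number for the type $(1,p^2)$.
\end{expl}

\subsection{Recovering the classes}

Fix a prime $\ell\neq p$, and fix the prime-to-$p$ part of the type.

\begin{prop}\label{prop-recover}
There is a function $z$ on isomorphism classes of abelian $p$-groups with at most $h$ generators, with values in $\Hom(\wedge^*(V^{\oplus n}),H^*(Y_\CC,\QQ_\ell))$, having the following property. For every ordinary $(A_0,\lambda_0)$ with the fixed prime-to-$p$ type and every lift $\A_\xi$, of type $d$ and twist $T$,
$$Z_Y(d)=\Phi(\widehat\Delta,T),$$
where $\Phi$ is defined as in Section \ref{sec-twisted} with $s=m+1$.
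\end{prop}

\begin{proof}
Trivialize Tate twists, and identify the $\ell$-adic cohomology of $Y_\FF$ and $Y_\CC$ by smooth proper base change. Choose a symplectic isomorphism from $V\otimes\QQ_\ell$ to $H^1(\hA_0,\QQ_\ell)=V_\ell A_0$. It induces one for every lift, and by $\Sp(V)$-invariance it can be used to compute $Z_Y(d)$. The class
$$(\rho,\ev)_*f^![H^0(A_0)]$$
on $Y_\FF\times\hA_0^n$ is a correspondence. It defines a linear map $z(A_0)$ from $\wedge^*(V^{\oplus n})$ to $H^*(Y_\CC,\QQ_\ell)$.

Let $Q\subset\Delta$ and let $\pi:A_0\to A_0/Q$ be the quotient. The \'etale group $Q$ is isotropic in $\ker\lambda_0$, since $\FF$ has no non-trivial $p$-power root of unity. So $\lambda_0$ descends to a unique polarization of $A_0/Q$ \cite[\S23]{Mum}. The dual $\widehat\pi$ is injective on $\FF$-points, so the group attached to $A_0/Q$ is $\Delta/Q$. The prime-to-$p$ type is unchanged.

Composition with $\pi$ is a closed immersion $H_X(A_0/Q)\to H_X(A_0)$, with image the locus $\phi(Q)=0$. It sends $[H^0(A_0/Q)]$ to $[H^Q(A_0)]$, and $\ev_i(\phi'\pi)=\widehat\pi(\ev_i(\phi'))$. The map $\widehat\pi^*=V_\ell\pi$ is a symplectic isomorphism, which we use to transport the frame. With this choice, $[H^Q(A_0)]$ defines the map $z(A_0/Q)$.

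Specialization commutes with $f^!$, with proper push-forward, and with the cycle class on the smooth proper $R$-scheme $Y\times\widehat\A_\xi^{\,n}$ \cite[\S20.3]{Ful}. Propositions \ref{prop-universal}(i) and \ref{prop-special} therefore give
\begin{equation}\label{eq-Zz}
Z_Y(d)=\sum_{Q:\;T=0\text{ in }\wedge^2\widehat Q}|Q|^{m+1}\,|{\wedge^2}Q|\;z(A_0/Q).
\end{equation}

Apply this to the canonical lift. The left side only depends on the isomorphism class of $\Delta$, and the term $Q=0$ is $z(A_0)$. By induction on $|\Delta|$, the map $z(A_0)$ only depends on that isomorphism class, and not on $A_0$ or on the frame. Every group with at most $h$ generators occurs, for a product of ordinary elliptic curves. This defines $z$.

Finally, let $\Gamma_1\subset\widehat\Delta$ be the annihilator of $Q$. Then $\Gamma_1\simeq\Delta/Q$ and $\widehat\Delta/\Gamma_1=\widehat Q$, so the right side of \eqref{eq-Zz} is $\Phi(\widehat\Delta,T)$.
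\end{proof}

We write $Z_S[\mu]$ for the class of the type with the fixed prime-to-$p$ part and with $\mu(p)=\mu$.

\begin{prop}\label{prop-step}
Let $1\leqslant b\leqslant a$, and let $\nu$ have $r\leqslant h-2$ parts, all at least $a$. For every family,
$$Z_S[\nu,a,b]-Z_S[\nu,a+1,b-1]=p^{b(2m+2r+3)}\,Z_S[\nu,a-b].$$
\end{prop}

\begin{proof}
By Proposition \ref{prop-universal}, we may take $S=Y$ and use $\QQ_\ell$-coefficients. Reorder the entries $d_i$ of the first type so that $v_p(d_1)=b$ and $v_p(d_2)=a$. Let $E$ be an ordinary elliptic curve, let $A_0=E^h$, and let $\lambda_0=\mathrm{diag}(d_1,\dots,d_h)$. If $x_i$ generates the Tate module of the $i$-th factor, then $M$ has basis $(x_i)$ and $M'$ has basis $(x_i/d_i)$. The canonical lift gives $Z_Y[\nu,a,b]=\Phi(\widehat\Delta,0)$.

Define $\xi$ by $\xi(x_2,x_1/d_1)=1/p$, with value zero on the other pairs of basis vectors. Then
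$$\tau=-\frac{d_1}p\,x_1^*\wedge x_2^*.$$
This form is integral, so $\lambda_0$ lifts. The twist $T$ is as in Lemma \ref{lem-twist}.

The lift $\A_\xi$ is the product of a polarized abelian surface and of $h-2$ canonical lifts of $E$. On the surface, for $j\leqslant b$, the homomorphism $\lambda_0/p^j$ lifts if and only if $d_1/p^{j+1}\in\ZZ_p$, that is, if $j\leqslant b-1$. A homomorphism of abelian schemes over $R$ is divisible by $p^j$ exactly when it is so on the geometric generic fiber, because the $p^j$-torsion is flat. So the polarization of the generic surface is divisible by $p^{b-1}$ and not by $p^b$. Its degree is unchanged, so the $p$-part of its type is $(p^{b-1},p^{a+1})$. Hence $Z_Y[\nu,a+1,b-1]=\Phi(\widehat\Delta,T)$.

By Lemma \ref{lem-twist} with $s=m+1$, the difference is $p^{b(2m+2r+3)}\Phi(\Gamma^-,0)$. Proposition \ref{prop-recover}, applied to a canonical lift of the third type, gives $\Phi(\Gamma^-,0)=Z_Y[\nu,a-b]$.
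\end{proof}

\subsection{The multiple cover formula}

\begin{theo}\label{theo-main}
Let $g\geqslant h\geqslant1$. For every family $S$ and every type $d$, we have
$$Z_S(d_1,\dots,d_h)=\sum_{k^2|D}\kappa_d(k)\,k^{2g-2h+1}\,Z_S(1,\dots,1,D/k^2)$$
as linear maps $\wedge^*(V^{\oplus n})\to H^*(S,\QQ)$.
\end{theo}

\begin{proof}
Fix $p$ and the prime-to-$p$ part of the type. For a partition $\mu$ with at most $h$ parts, set
$$Z'[\mu]=\sum_{0\leqslant2j\leqslant|\mu|}K_j(\mu;p^2)\,p^{j(2m+1)}\,Z_S[\,|\mu|-2j\,].$$
If $\mu$ has at most one part, then $(1-t)F_\mu=1-t^{|\mu|+1}$, so $Z'[\mu]=Z_S[\mu]$. Lemma \ref{lem-F}(ii) gives
$$K_j((\nu,a,b);p^2)-K_j((\nu,a+1,b-1);p^2)=p^{2b(r+1)}K_{j-b}((\nu,a-b);p^2).$$
Since $2b(r+1)+b(2m+1)=b(2m+2r+3)$, the function $Z'$ satisfies the relation of Proposition \ref{prop-step}. This relation reduces every partition to those with at most one part, so $Z'=Z_S$.

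The identity $Z_S[\mu]=Z'[\mu]$ replaces the $p$-part of the type by cyclic groups and leaves the other primary parts unchanged. Applying it in turn to each prime dividing $D$ gives the formula.
\end{proof}

\begin{rem}
Suppose that a coordinate of $Z_S(1,\dots,1,D)$ is the $D$-th coefficient of a normalized Hecke eigenform of weight $2m+2$, with Hecke roots $\alpha_p,\alpha'_p$. The same coordinate of $Z_S(d)$ is then
$$\prod_p\alpha_p^{|\mu(p)|}F_{\mu(p)}(\alpha'_p/\alpha_p),\qquad\text{with }q=p^2.$$
This has the shape of the Fourier coefficients of Ikeda-type lifts \cite{Yam}, which involve the local densities of alternating forms \cite{HS}. This analogy suggested the formula. It plays no role in the proof.
\end{rem}

\section{Consequences and computations}\label{sec-conseq}

\subsection{Noether--Lefschetz cycles}

\begin{coro}\label{coro-NL}
Let $X$ be a complex toroidal compactification as in (U2), and let $n=0$.
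\begin{enumerate}[label=(\roman*)]
\item The class $Z_X(d)\in H^{2c}(X,\QQ)$ is that of the closure of the cycle of triples $(B,\theta,\phi:A\to B)$ with $\phi^*\theta=\lambda$. It is non-zero.
\item Fix an elliptic curve $E$ and a principally polarized $A'$ of dimension $h-1$. Let $W(D)$ be the class of the closure of the cycle of products $A'\times B'$, where $B'$ is principally polarized of dimension $g-h+1$ and endowed with a homomorphism $E\to B'$ of degree $D$ for the polarization. Then
$$Z_X(d)=\sum_{k^2|D}\kappa_d(k)\,k^{2g-2h+1}\,W(D/k^2).$$
\end{enumerate}
\end{coro}

\begin{proof}
(i) By Proposition \ref{prop-H}, $H_X(A)$ is smooth with dense interior, and its reduced class is its fundamental class. It is not empty: the quotient of $A$ by a Lagrangian subgroup of $\ker\lambda$ is principally polarized, and we may multiply it by any principally polarized variety of dimension $m$. A non-zero effective cycle on a projective variety has a non-zero class.

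(ii) For a cyclic type, take $A=A'\times E$ with a polarization of degree $D$ on $E$. As $\theta$ pulls back to a principal polarization of $A'$, the map $\phi$ embeds $A'$ as a direct factor of $(B,\theta)$. It sends $E$ to the complementary factor. So $Z_X(1,\dots,1,D)=W(D)$, and Theorem \ref{theo-main} applies.
\end{proof}

\begin{expl}
For $\mu=(1^h)$, submodules are subspaces, so $K_j=\binom hj_q-\binom h{j-1}_q$. For fourfolds and any $g\geqslant4$, we get
$$Z_X(p,p,p,p)=W(p^4)+p^{2g-7}(p^2+p^4+p^6)\,W(p^2)+p^{4g-14}(p^4+p^8)\,W(1).$$
When $g=h$, the degree of $Z_X(d)$, divided by that of $W(1)$, is the number of Lagrangian subgroups of $\ker\lambda$. For a cyclic type this number is $\sigma_1(D)$. For $g=h=4$ and $p=2$, the formula gives
$$31+168\cdot7+1088=2295=3\cdot5\cdot9\cdot17,$$
which is indeed the number of Lagrangian subspaces of $\FF_2^8$.
\end{expl}

\begin{rem}\label{rem-chow}
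In Chow groups, the classes do not depend on the type alone. Take $g=h=11$ and $\lambda$ principal. The cycle $H_X(A)$ is then the fiber over $[A]$ of the map forgetting the level structure. There is a non-zero Siegel cusp form of degree $11$, weight $12$ and level one \cite{BFW}. It gives a holomorphic top form on $X$ that is invariant under change of level structure. By the argument of \cite{BS}, these fibers are not all rationally equivalent. This does not exclude a Chow-valued formula for small $h$, which we leave open.
\end{rem}

\subsection{Curves in abelian varieties}

Let $g\geqslant h\geqslant2$. Take $S=\Mbar_{g,n+1}$, with markings $x_0,\dots,x_n$. Let $G$ be the relative Jacobian of multidegree zero, and let $s_i=\pm\O(x_i-x_0)$, with the sign fixed below. Let $M_0$ be the space of stable maps to $\hA$ of class $\beta$ that send $x_0$ to the origin. The full space of stable maps is $M_0\times\hA$, and its reduced class is the product of that of $M_0$ with $[\hA]$.

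\begin{prop}\label{prop-GW}
There is an isomorphism $M_0\simeq H_S(A)$ over $S$, compatible with the evaluation maps and with the reduced classes.
\end{prop}

\begin{proof}
Since $\hA$ contains no rational curve, a map to $\hA$ is stable exactly when its marked source is stable. Consider a family of stable curves $C$. Both a map $C\to\hA$ sending $x_0$ to $0$ and a homomorphism $A\to\Pic^0(C)$ amount to a line bundle on $A\times C$, trivialized along $0\times C$ and $A\times x_0$. The form $\phi^*\theta$ on $H^1(\hA,\ZZ)$ is the pull-back of the cup product of the normalization of $C$. So it corresponds to the class of the curve. This gives the isomorphism.

For the appropriate sign of $s_i$, the bundle $\P_i$ is the restriction to $x_i$ of the universal line bundle trivialized at $x_0$. This holds on smooth curves, hence everywhere by uniqueness of the extension. So $\ev_i$ is the image of $x_i$.

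Relative to $S$, the obstruction bundle of $M_0$ is $H^1(C,\O_C)\otimes T_0\hA\simeq(\Lie G)^{\oplus h}$. The semiregularity map sends it onto a trivial bundle of rank $\binom h2$, and the normal cone of $M_0\to S$ is supported in the kernel. The reduced class of \cite{BOPY} is the intersection of this cone with the zero section of the kernel. The kernel has rank $c$ and total Chern class $c(\Lie G)^h$. By \cite[Example 4.1.8]{Ful}, see also \cite{Sie}, this intersection is the class of Definition \ref{def-red}.
\end{proof}

\begin{coro}\label{coro-GW}
The reduced Gromov--Witten classes of $M_0$, with arbitrary insertions, satisfy the formula of Theorem \ref{theo-main} in $H^*(\Mbar_{g,n+1},\QQ)$.
\end{coro}

We finish by comparing this statement with the usual forms.

\subsubsection{Surfaces} By Example \ref{ex-low}, the sum is over $k|d_1$, with coefficient $k^{2g-1}$. Let $A_k$ have type $(1,D/k^2)$, and let $\iota_k:H^1(\hA)\to H^1(\hA_k)$ send a frame to a frame. The map $\varphi_k=k^{-1/2}\iota_k$ preserves the point class and carries $\beta/k$ to the primitive class of $\hA_k$.

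An insertion $\gamma\in H^{2j}(\hA^{n+1})$ on $M_0\times\hA$ gives, after integration over the translations, an insertion of degree $2j-4$ on $M_0$. On the latter, $\iota_k=k^{j-2}\varphi_k$. So the class with insertion $\gamma$ is the sum over $k|d_1$ of $k^{2g-3+j}$ times the primitive class with insertion $\varphi_k(\gamma)$. This is the formula of \cite{Ob1,BC}. For $g$ point insertions we have $j=2g$, and we recover \eqref{eq-points}.

\subsubsection{Threefolds} For $n=0$, the space $M_0$ is the universal curve over the space of stable maps modulo translation. Integrating the cotangent class gives $2g-2$ times the quotient invariant $\mathsf N_{g,d}$ of \cite{BOPY}. Example \ref{ex-low} then yields, for $g\geqslant3$,
$$\mathsf N_{g,(d_1,d_2,d_3)}=\sum_{k|d_1d_2,\ k^2|D}\Bigg(\sum_{\delta|\gcd(k,\,d_1,\,d_1d_2/k,\,D/k^2)}\delta^2\Bigg)k^{2g-3}\,\mathsf N_{g,(1,1,D/k^2)}.$$
This is the formula conjectured in \cite[\S7.6]{BOPY}, for non-degenerate classes.

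\subsubsection{Higher dimension} For $h\geqslant4$ we have $c-(3g-3)=(h-3)(g-1-h/2)>0$. The reduced class is pulled back from $\Mbar_g$, so it vanishes. The non-zero relations of Corollary \ref{coro-NL} are then invisible on the Jacobian locus.

\end{document}
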